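\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\ital}[1]{\medskip\noindent{\em #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hspace{.2cm}$\square$\pagebreak[2]\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\half}{{\mathbb H}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\chat}{\widehat{\cx}}
\newcommand{\lie}{{\mathfrak g}}
\newcommand{\wt}{\widetilde}
\newcommand{\bdry}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calV}{{\mathcal V}}
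\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\title{\bf On the uniformity of hyperbolic Dehn surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The drilling theorem controls the effect of removing closed
geodesics of small total length from a geometrically finite hyperbolic
3-manifold. We prove that it is enough for each geodesic to be short.
From any complete hyperbolic 3-manifold one can drill any family of
geodesics of length at most $\ell$, finite or infinite, with
bi-Lipschitz distortion $1+C\ell$ outside their Margulis tubes, where
$\ell$ is small and $C$ is universal. We prove the corresponding
theorems for Dehn filling and for the deformation and global rigidity
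of cone-manifolds.
\end{abstract}
{\scriptsize\tableofcontents}

\section{Introduction}

By Thurston's Dehn surgery theorem \cite{Th}, a cusped hyperbolic
3-manifold changes very little when its cusps are filled along
sufficiently long slopes. In his argument the meaning of ``sufficiently
long'' depends on the manifold. Hodgson and Kerckhoff found a bound
that does not \cite{HK2,HK3}. Brock and Bromberg used their methods to
prove the {\em drilling theorem}: removing a short geodesic alters the
metric only slightly outside its Margulis tube \cite{BB}. The theorem
was devised for the density conjecture, and it has since been used to
study tameness \cite{BBES} and the topology of deformation spaces
\cite{Br2,Mag}.

When there are several geodesics, these results require the {\em sum}
of their lengths to be small. They therefore do not apply to a manifold
with a great many short geodesics, although the effect of each one is
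concentrated near its own tube.
\begin{question}
Is it enough that each geodesic be short?
\end{question}
We show that it is, and that no finiteness hypothesis is needed on the
manifold either.

Fix a number $\sigma_0>0$ well below the Margulis constant. Call a tube
or a rank-2 cusp {\em standard} if the shortest essential curve on its
flat boundary torus has length $\sigma_0$.

\begin{theorem}{\sc Uniform Drilling}\label{thm:drill}
There are universal constants $\ell_0>0$ and $C$ with the following
property. Let $M$ be any complete hyperbolic 3-manifold, and let
$\calC$ be any family of closed geodesics in $M$, each of length at
most $\ell\le\ell_0$. Then $M\setminus\calC$ has a complete hyperbolic
metric, and the complement of the standard tubes about $\calC$ in $M$
is $(1+C\ell)$-bi-Lipschitz to the complement of horoball neighborhoods
of the new cusps.
\end{theorem}

For the reverse operation, let $T$ be a cusp torus and let
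$c\in H_1(T;\reals)$. The {\em relative length} of $c$ is its flat
length divided by the systole of $T$. Its {\em normalized length}
$\hat L(c)$ is its flat length divided by $\sqrt{\area T}$. The
relative length is always at least $0.9\,\hat L(c)$, and it is much
larger if $T$ is long and thin.

\begin{theorem}{\sc Uniform Filling}\label{thm:fill}
There are universal constants $L_0$ and $C$ with the following
property. Let $N$ be any complete hyperbolic 3-manifold. For each $T$
in a family of rank-2 cusps choose $c_T\in H_1(T;\reals)$ of relative
length at least $L\ge L_0$. Then $N$ has a hyperbolic structure $N(c)$
with Dehn surgery coefficients $c_T$, complete at all other ends. The
complement in $N$ of the standard neighborhoods of these cusps is
$(1+CL^{-2})$-bi-Lipschitz to the complement of tubes in $N(c)$.

In particular, if the $c_T$ are slopes then the Dehn filling of $N$
along them has a complete hyperbolic metric, and its core geodesics
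have lengths $2\pi\hat L(c_T)^{-2}(1+O(L^{-2}))$.
\end{theorem}

Thus hyperbolic Dehn surgery space contains a product of neighborhoods
of infinity whose size depends neither on the manifold nor on the
number of cusps. The proof also applies when the initial structure is
singular.

\begin{theorem}\label{thm:cone}
For each $\sigma>0$ there are $\eps_0>0$ and $C$ with the following
property. Let $M$ be a closed hyperbolic cone-manifold whose singular
locus is a link. Suppose that the components have disjoint tubes
bounded by tori of systole at least $\sigma$, and that their
cone-angles and lengths satisfy $\alpha_i\ell_i\le\eps\le\eps_0$ for
each $i$.
\begin{enumerate}
\item The cone-angles can be decreased independently to zero through
cone-manifolds, with bi-Lipschitz distortion at most $1+C\eps$ on the
complement of the tubes.
\item If two such cone-manifolds are related by a homeomorphism
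preserving the singular locus and the cone-angles, they are isometric.
\end{enumerate}
\end{theorem}

The first theorem reduces the geometry of an arbitrary hyperbolic
3-manifold to the case with no short geodesics. The second makes the
volume asymptotics of Neumann and Zagier \cite{NZ} uniform.

\begin{cor}\label{cor:systole}
For all $\ell$ below a universal constant, every complete hyperbolic
3-manifold is a Dehn filling of one whose closed geodesics all have
length at least $\ell/2$. The two are $(1+C\ell)$-bi-Lipschitz outside
the tubes and cusps involved.
\end{cor}

\begin{cor}\label{cor:volume}
If $N$ has finite volume and the $c_T$ are slopes of relative length at
least $L\ge L_0$, then, with a universal implied constant,
$$\vol N-\vol N(c)=\bigl(1+O(L^{-2})\bigr)\sum_T\frac{\pi^2}{\hat L(c_T)^2}.$$
\end{cor}

\head{Earlier work.} The cone-deformation theory of
\cite{HK1,HK2,HK3,Br1} bounds the $L^2$-norm of an infinitesimal
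deformation by a sum of boundary terms, one for each tube. This is the
origin of the hypothesis on total length in \cite{BB}, and of the
hypothesis on $\sum\hat L(c_T)^{-2}$ in \cite{HK3}. The same hypotheses
appear in the effective theorems of Futer, Purcell and Schleimer
\cite{FPS1} and in their extension to tame manifolds \cite{FPS2}.

The closest result known to us is that of Hamenst\"adt and J\"ackel
\cite{HJ}. They allow arbitrarily many tubes, provided these are
sparse: the number within distance $r$ of any point must grow at a slow
exponential rate. They also show that a metric with curvature close to
$-1$ need not be close to the hyperbolic metric. So our theorems do not
follow simply from the existence of a good approximate solution. Global
rigidity of cone-manifolds with cone-angles at most $\pi$ is due to
Kojima \cite{Ko}. Theorem~\ref{thm:cone} puts no separate bound on the
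angles, but it requires deep tubes.

\head{Cancellation at short curves.} In the universal cover, the
influence of one tube at distance $r$ has size about $\ell e^{-2r}$,
and there may be $e^{2r}$ tubes at that distance. Every scale can
therefore contribute $\ell$, and the sum of absolute values diverges.
Some cancellation is required.

It is supplied by the tubes themselves. An infinitesimal deformation
gives a vector field $V$ on the sphere at infinity. Behind each deep
tube lies a round disk, nearly invariant under a short curve, on which
periodicity forces the mean of $\dbar V$ to be small. Almost every line
of sight meets such a disk before it comes close to the core of any
tube. The near tubes thus screen the far ones.

Cancellation over disks of this kind is the central idea of McMullen's
proof that cusps are dense \cite{Mc1}. We also borrow the limiting
vector fields of his inflexibility theorem \cite{Mc2}, and the visual
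averaging of Thurston \cite{Th}. No Hodge theory is used, so the
argument gives a new proof even for a single geodesic.

\head{Scheme of the proof.}

\ital{I. Deforming the ends.} We work with a compact hyperbolic
manifold $W$ bounded by the tori of deep tubes and cusps, and we measure
a deformation $\rho$ of its holonomy by a supremum norm $\|\rho\|$. If
the short curves remain nearly parabolic, the deformation extends far
into the tubes with only a bounded loss (Lemma~\ref{lem:standard}).

\ital{II. Cancellation.} We pass to limits of very small deformations
and prove the estimate on a single disk (Lemma~\ref{lem:cancel}).

\ital{III. Inflexibility.} A covering argument shows that every such
limit is trivial. It follows that if $\|\rho\|$ is small at all, then
it is bounded by a constant times the largest deviation of a short
curve from being parabolic (Theorem~\ref{thm:inflexible}).

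\ital{IV. The polydisk.} This estimate makes the boundary trace map
proper over a polydisk of fixed radius. Thurston's dimension count then
makes it surjective (Theorem~\ref{thm:polydisk}).

\ital{V. Conclusion.} Step IV settles the finite volume case. Since the
constants are universal, the results pass to geometric limits. By the
density theorem, every hyperbolic 3-manifold is such a limit.

\ital{Limitations.} Our constants come from a compactness argument and
are not explicit. In infinite volume we make no claim of uniqueness.
Global rigidity of cone-manifolds with long singular components is not
addressed.

\section{Preliminaries}

Manifolds are connected and oriented, and bi-Lipschitz constants refer
to path metrics. We fix a small number $\mu>0$. Unless otherwise
stated, constants $C$ and those implicit in $O(\cdot)$ and $\asymp$
depend only on $\mu$, as does the meaning of ``small''.

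\head{Killing fields.} Let $G=\PSL_2(\cx)$, and regard its Lie algebra
$\lie$ as the space of holomorphic vector fields on $\chat$. Each
$x\in\half^3$ determines a Hermitian norm on $\lie$, with
$|\Ad(g)Z|_{gx}=|Z|_x$ and $|Z|_y\le e^{d(x,y)}|Z|_x$. In the upper
half-space,
\begin{equation}\label{eq:norm}
|Z|_{(z,t)}\asymp |Z(z)|/t+|Z'(z)|+t|Z''(z)|.
\end{equation}
We put $o=(0,1)$. We say $g=1+O(\delta)$ {\em at $x$} if $g=\exp Z$
with $|Z|_x=O(\delta)$.

For $X\in\lie$ let $0,\pm u(X)$ be the eigenvalues of $\ad X$, so that
$\tr^2\exp X-4=4\sinh^2(u/2)$. The quadratic form $u^2$ is
nondegenerate, and its level sets in $\lie\setminus\{0\}$ are the
adjoint orbits. The stabilizer of $X\ne0$ is $\exp(\cx X)$. If $g\ne1$
and $\tr^2g$ is near $4$, then $\log g$ denotes the unique logarithm
with $u$ near $0$.

\head{Tubular ends.} Let $p\in\half^3$ and $X\in\lie$ satisfy
$\mu\le|X|_p\le1/\mu$, with $u=u(X)$ small. Let $R$ be the distance from
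$p$ to the axis of $X$, and let $p_s$ be the point at distance $s$ from
$p$ toward the axis. If $u=0$ then $R=\infty$, and $p_s$ moves toward
the zero of $X$. The map
$$(w,s)\mapsto\exp(wX)p_s$$
pulls back a hyperbolic metric to $\cx\times[-1,R)$. We call $s$ the
{\em depth}. We have $|u|\asymp e^{-R}$. For $s\le R-1$ we have
$|X|_{p_s}\asymp e^{-s}$, and a displacement $dw$ at depth $s$ has
length $\asymp e^{-s}|dw|$.

For a lattice $\Lambda\subset\cx$, the quotient
$(\cx/\Lambda)\times[0,R)$ is the {\em tubular end} with data
$(X,p,\Lambda)$. If $u=0$ it is a cusp. Otherwise its {\em Dehn surgery
coefficient} is
$$c=\pm2\pi i/u\in\cx=H_1(\cx/\Lambda;\reals).$$
If $c=(2\pi/\alpha)m$ with $m\in\Lambda$ primitive, the completion of
the end is a solid torus with meridian $m$ and cone-angle $\alpha$. Its
core has length
\begin{equation}\label{eq:core}
\area(\cx/u\Lambda)/\alpha=\alpha\area(\cx/\Lambda)/|m|^2 .
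\end{equation}

\begin{defn}
A {\em piece} is a compact hyperbolic 3-manifold $W$ with nonempty
boundary whose boundary components $T$ have disjoint collars isometric
to $(\cx/\Lambda_T)\times[-1,0]$, for data $(X_T,p_T,\Lambda_T)$ as
above. We require that $1$ be a shortest nonzero vector of $\Lambda_T$.
\end{defn}

Let $\gamma_T$ be the curve on $T$ given by $1\in\Lambda_T$, and put
$u_T=u(X_T)$. We write $W_h$ for $W$ with its ends attached down to
depth $h\le\min R_T-1$. A {\em tubular structure} is a piece with the
whole of each end attached. The developing map and holonomy of $W$ are
denoted $\dev$ and $\rho_0$.

Removing from a finite volume manifold its standard cusps, and the
standard tubes about some geodesics of length at most $\ell$, gives a
piece with a universal value of $\mu$. Here $\ell$ must be small enough
for these tubes to exist and have large radius \cite{BM}. Each boundary
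torus has area bounded below. About a geodesic of length $\ell_T$ with
cone-angle $\alpha_T$ this area is $\alpha_T\ell_T\sinh R\cosh R$, so
\begin{equation}\label{eq:short}
|u_T|^2\le C\alpha_T\ell_T .
\end{equation}

\head{Gauges.} Let $W$ be a piece and let $\rho\colon\pi_1(W)\to G$ be
a representation.

\begin{defn}
A {\em $\delta$-gauge} for $\rho$ is a locally Lipschitz map
$F\colon\wt W\to G$ such that
$$F(\beta x)=\rho(\beta)F(x)\rho_0(\beta)^{-1}\quad(\beta\in\pi_1W),
\qquad |F^{-1}dF|_{\dev x}\le\delta\,|dx| ,$$
the inequality holding along every Lipschitz path. We let $\|\rho\|$ be
the least such $\delta$, or $\infty$ if there is none.
\end{defn}

Conjugating $\rho$ multiplies $F$ on the left by a constant. By
Ascoli's theorem the least $\delta$ is attained, and
$\{\|\rho\|\le\delta\}$ is compact modulo conjugation. A gauge is a
section of a flat bundle over the compact manifold $W$. Using a
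partition of unity it can be varied continuously with $\rho$, so
$\{\|\rho\|<\delta\}$ is open.

For small $\delta$, the map $x\mapsto F(x)\dev(x)$ is
$\rho$-equivariant and locally $(1+C\delta)$-bi-Lipschitz. It is
therefore the developing map of a new hyperbolic metric on $W$. We set
$$\tau_T(\rho)=\tr^2\rho(\gamma_T)-4,\qquad
\eps(\rho)=\max_T\bigl(|u_T|^2+|\tau_T(\rho)|\bigr).$$

The next lemma describes a gauge along a geodesic of any length.

\begin{lem}\label{lem:ray}
Let $g_t\in G$, for $t_0\le t\le t_1$, satisfy
$|g_t^{-1}\dot g_t|_{(z,t)}\le\delta/t$ with $\delta$ small. Put
$A_t=g_t''(z)/g_t'(z)$. If $t_1|A_{t_1}|\le\theta\le1$, then for all $t$
$$t|A_t|\le\max(\theta,C\delta),\qquad
|\partial_tg_t(z)|\le C\delta|g_t'(z)|,\qquad
|\partial_t\log g_t'(z)|\le C\delta/t .$$
\end{lem}

\head{Proof:} With $Z=g^{-1}\dot g$ we have $\dot g=g'Z$. Differentiating
in $z$, and using $A'=A^2/2$, gives
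$$\partial_t\log g'=AZ+Z',\qquad \dot A=\tfrac12A^2Z+AZ'+Z''.$$
By (\ref{eq:norm}), $|\dot A|\le C\delta(|A|+1/t)^2$. Hence $t|A|$
decreases with $t$ whenever it lies between $C\delta$ and $2$. This
gives the first inequality, and the others follow from (\ref{eq:norm}).
\qed

Note that $t|A_t|/2=t/|z-g_t^{-1}(\infty)|$ is the tangent of half the
angle at $(z,t)$ between $\infty$ and $g_t^{-1}(\infty)$.

\section{Deformations of tubular ends}

In this section we put a gauge in standard form at the boundary and
extend it into the ends. It is essential that the constant $C$ below
does not depend on $h$.

\begin{lem}\label{lem:standard}
Let $F$ be a $\delta$-gauge for $\rho$, where $\eps=\eps(\rho)\le\delta$
and $\delta$ is small. Then $\rho$ has a $C(\delta+\eps e^{2h})$-gauge
$\hat F$ on $W_h$, with $F^{-1}\hat F=1+O(\delta)$ at every point of
$\wt W$. On each lifted end, after conjugating $\rho$,
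\begin{equation}\label{eq:standard}
\hat F(w,s)=\exp(\psi(w)X')\exp(-wX)\qquad(s\ge0).
\end{equation}
Here $X'=\log\rho(\gamma)$ satisfies $|X'-X|_p\le C\eps$, and
$\psi(w)-w$ is $C\delta$-Lipschitz. Moreover there is a real-linear map
$J$ of $\cx$ with $\|J-\mathrm{id}\|\le C\delta$ such that, for
$\lambda\in\Lambda$,
$$\psi(w+\lambda)=\psi(w)+J\lambda,\qquad
\rho(\lambda)=\exp\bigl((J\lambda)X'\bigr).$$
\end{lem}

\head{Proof:} We take norms at $p$. Let $E(w)=F(w,0)\exp(wX)$. Then
$E(w+\lambda)=\rho(\lambda)E(w)$ and
$$E^{-1}dE=X\,dw+O(\delta)|dw| .$$
Integrating from $w$ to $w+1$ shows that $E^{-1}\rho(\gamma)E$ is
within $O(\delta)$ of $\exp X$. Thus $\Ad(E)^{-1}X'=X+O(\delta)$. Since
$u(X')^2-u(X)^2=O(\eps)$, we may conjugate $\rho$ so that
$|X'-X|\le C\eps$.

Now $\Ad(E)^{-1}X'$ is a point of the orbit of $X'$ within $O(\delta)$
of $X'$. Hence
$$E(w)=\exp(\psi(w)X')\exp Y(w),$$
where $Y(w)=O(\delta)$ is orthogonal to $X'$ and is uniquely determined.
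We may choose $\psi$ continuous on $\cx$. Differentiation gives
$$X'(d\psi-dw)+dY=O(\delta)\bigl(|dw|+|d\psi|+|dY|\bigr),$$
so $d\psi-dw$ and $dY$ are $O(\delta)|dw|$. Each $\rho(\lambda)$ fixes
$X'$. It follows that $Y$ is periodic and that $\psi(w+\lambda)-\psi(w)$
is a constant $J\lambda$, with the stated properties.

Let $F_0(w)$ be the right side of (\ref{eq:standard}). It is
equivariant, and at depth $s$ the norm of $F_0^{-1}dF_0$ is
$$|X'd\psi-X\,dw|_{p_s}\le C(\delta e^{-s}+\eps e^{s})|dw| .$$
Since $dw$ has length $\asymp e^{-s}|dw|$, this is the required bound.
On the collar $-1\le s\le0$, both $\log(F_0^{-1}F)$ and its derivative
are $O(\delta)$. There we interpolate by
$\hat F=F_0\exp(-s\log(F_0^{-1}F))$, and elsewhere on $\wt W$ we keep
$F$. \qed

\head{The deformed structure.} Call a gauge of the form
(\ref{eq:standard}) {\em standard}. Its developing map sends the
boundary point $(w,0)$ to $\exp(\psi(w)X')p$. We may therefore attach to
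the new metric on $W$, by means of $\psi$, the tubular end with data
$(X',p,J\Lambda)$. This gives a tubular structure with holonomy $\rho$.
If $u(X)=u(X')=0$, the bi-Lipschitz map extends over the cusp by
$(w,s)\mapsto(\psi(w),s)$.

\begin{lem}\label{lem:visible}
Let $F$ be a $\delta$-gauge for $\rho$ on $W_h$, with
$\eps(\rho)\le\delta$ small. Suppose a geodesic segment in $\wt W_h$
runs from $x$ to $y\in\bdry\wt W$, where it enters an end
perpendicularly. Let $\xi$ be the endpoint of the developed ray, and let
$\gamma$ be the short curve of this end. Then for each fixed point
$\zeta$ of $\rho(\gamma)$, the angle at $\dev x$ between $F(x)^{-1}\zeta$
and $\xi$ is $O(\sqrt\delta)$.
\end{lem}

\head{Proof:} We saw that $\Ad(F(y))^{-1}X'=X+O(\delta)$ at $y$. Its
zeros are therefore within angle $O(\sqrt\delta)$ of $\xi$, as seen from
$y$. Normalize so that $\xi=\zeta=\infty$, and apply
Lemma~\ref{lem:ray} from $y$ down to $x$. \qed

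\begin{cor}\label{cor:irreducible}
If $\|\rho\|$ and $\eps(\rho)$ are small, then $\rho$ is irreducible.
\end{cor}

\head{Proof:} Expand the collars of $\bdry W$ until they first touch.
The boundary is concave, so there are no focal points, and we obtain a
geodesic arc perpendicular to $\bdry W$ at both ends. Apply
Lemma~\ref{lem:visible} at its midpoint in both directions. We find two
nearly parabolic elements with no common fixed point. \qed

\begin{lem}\label{lem:unique}
Let $W$ be a piece all of whose ends are cusps. If $\eps(\rho)\le\delta$
and $\delta$ is small, any two standard $\delta$-gauges $F_1,F_2$ for
$\rho$ give the same maps $J$ and isometric tubular structures.
\end{lem}

\head{Proof:} Here $\wt W$ is the complement of a family of horoballs in
$\half^3$. Fix a large constant $h$ and a point $x\in\wt W$. Follow the
ray from $x$ toward any parabolic point until it first reaches depth $h$
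in a horoball. The ray from $x$ to the base of that horoball makes an
angle $O(e^{-h})$ with the first, and it stays in $\wt W_{h+1}$ until it
meets the horoball perpendicularly.

So Lemma~\ref{lem:visible} applies in three well-separated directions.
The element $F_1(x)^{-1}F_2(x)$ nearly fixes each of them, and is
therefore $1+O(\sqrt\delta)$ at $x$. In particular
$\exp((\psi_2-\psi_1)X')$ stays near $1$. By continuity $\psi_2-\psi_1$
is bounded, so the maps $J$ agree.

The two developing maps are uniformly close. Lifting the short geodesics
between them gives a local isometry from $W$, with the second metric,
into the first tubular structure. It takes boundary tori to level tori,
and so extends over the ends along normal rays. The extension is a proper
local isometry inducing an isomorphism on $\pi_1$, hence an isometry.
\qed

\section{Cancellation at a short curve}\label{sec:cancel}

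Throughout this section and the next we consider pieces $W_n$ and
representations $\rho_n$ admitting $\delta_n$-gauges, where
\begin{equation}\label{eq:sequence}
\delta_n\to0\qquad\text{and}\qquad\eps(\rho_n)/\delta_n\to0 .
\end{equation}
Choose $h_n\to\infty$ with $\eps(\rho_n)e^{2h_n}\le\delta_n$. Then
$R_T-h_n\to\infty$ uniformly in $T$. By Lemma~\ref{lem:standard} there
are $C\delta_n$-gauges $F_n$ defined down to depth $h_n$. We often omit
the index $n$.

\head{Blow-ups.} Choose points $x_n\in\wt W_n$. The ball of radius $h_n$
about $x_n$ is isometric to a ball about $o\in\half^3$, and we identify
the two. After passing to a subsequence, the maps
$$\delta_n^{-1}\log\bigl(F_n(o)^{-1}F_n(x)\bigr)$$
converge locally uniformly to a map $Z\colon\half^3\to\lie$ with
$|dZ|_x\le C|dx|$.

By (\ref{eq:norm}), the vector $Z(x)(\xi)$ converges as $x$ tends to
$\xi\in\chat$ along any ray. The limit is a continuous vector field $V$
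on $\chat$, which we call a {\em blow-up} at $x_n$. In every half-space
model,
\begin{equation}\label{eq:zygmund}
|V(z')-Z(z,t)(z')|\le Ct\qquad\text{for }|z'-z|\le2t .
\end{equation}
Likewise, if $x$ is at distance $D$ along the ray from $y$ to $\xi$, then
$V(\xi)-Z(x)(\xi)$ has size $O(e^{-D})$ in the visual metric from $y$.

Suppose that $x_n\in\bdry\wt W_n$, and that the normal into the end
points straight down from $o$. Passing to a subsequence, the fields $X_n$
of these ends converge to $\kappa z^2\partial_z$ with $|\kappa|\asymp1$.
In the coordinate $w=-1/(\kappa z)$ this field is $\partial_w$. For
$K\ge1$ the closure of $\{\operatorname{Im}w>K\}$ is a disk $\Delta$ in
the $z$-plane. It has radius $\asymp1/K$, and $0\in\bdry\Delta$.

The estimate (\ref{eq:zygmund}) alone gives
$\oint_{\bdry\Delta}V\,dz=O(K^{-2})$. The short curve improves this.

\begin{lem}\label{lem:cancel}
In this situation $\bigl|\oint_{\bdry\Delta}V\,dz\bigr|\le CK^{-3}$.
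\end{lem}

\head{Proof:} Normalize $F_n(o)=1$, and let $g$ be the translation
$w\mapsto w+1$. Equivariance gives
$\rho(\gamma)=F(\gamma o)\rho_0(\gamma)$, and in the limit
$$Z(gx)=Z(go)+\Ad(g)Z(x).$$
The squared traces of $\rho(\gamma)$ and $\rho_0(\gamma)$ differ by
$o(\delta_n)$. Hence $Z(go)g$ is tangent to the conjugacy class of $g$.
That is, $Z(go)=Y-\Ad(g)Y$ for some $Y\in\lie$. Thus $Z-Y$ is
$g$-equivariant, and $V-Y=v(w)\partial_w$ with $v(w+1)=v(w)$.

Apply (\ref{eq:zygmund}) in the coordinate $w$. On the disk
$|w-iK|\le2$, the function $v$ is within $O(1)$ of a quadratic
polynomial $Q$. Periodicity gives $Q(w+1)-Q(w)=O(1)$ for $|w-iK|\le1$,
which bounds $Q'$ there. So $v$ is within $O(1)$ of a constant on the
whole line $\operatorname{Im}w=K$. Now
$$\Bigl|\oint_{\bdry\Delta}V\,dz\Bigr|
=\Bigl|\oint_{\bdry\Delta}(V-Y)\,dz\Bigr|
=|\kappa|^{-2}\Bigl|\int_{\operatorname{Im}w=K}v(w)\,\frac{dw}{w^4}\Bigr| .$$
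The constant integrates to zero, and the remainder is $O(K^{-3})$. \qed

\section{Uniform inflexibility}

The goal of this section is the following estimate, on which all of our
results rest.

\begin{theorem}{\sc Uniform Inflexibility}\label{thm:inflexible}
There are $\delta_0>0$ and $C_0\ge1$, depending only on $\mu$, such that
for every piece $W$ and every representation $\rho$ of $\pi_1(W)$,
$$\|\rho\|\le\delta_0\quad\Longrightarrow\quad\|\rho\|\le C_0\,\eps(\rho).$$
\end{theorem}

We first prove its infinitesimal form.

\begin{prop}\label{prop:trivial}
For any sequence satisfying (\ref{eq:sequence}), every blow-up $V$ lies
in $\lie$.
\end{prop}

\head{Proof:} Fix a smooth function $\chi$ supported in $\{|z|\le b\}$,
where $b\ge1$. We will show that $|\int V\dbar\chi|\le C/K$ for every
large $K$. Then $V$ is holomorphic on $\cx$ and continuous on $\chat$,
so $V\in\lie$. In this proof constants may depend on $\chi$, but not on
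$K$ or $n$. We take $n$ large after fixing $K$, and we put
$\eta=e^{-h_n}\to0$.

\ital{The visible region.} Fix a height $H$ that is large in terms of
$b$. For $|z|\le3b$, continue the downward vertical geodesic from $(z,H)$
as a geodesic in $\wt W_h$, parameterized by its developed height. Let
$t(z)$ be the height at which it first reaches $\bdry\wt W_h$, or $0$ if
it never does. The function $t$ is upper semicontinuous, and $t\le C\eta$.
These geodesics define a local isometry
$$\Phi\colon\{(z,t):|z|\le3b,\ t(z)<t\le H\}\to\wt W_h .$$
We regard $F$ as a function on the domain of $\Phi$. Let
$$r(z)=\max_{z'}\bigl(t(z')-|z-z'|\bigr)$$
be the least 1-Lipschitz majorant of $t$, and let $\calR$ be the part of
the domain above the graph of $r$.

We have $r>0$ almost everywhere. Indeed, at a density point $z$ of
$\{r=0\}$ we would have $r(z')=o(|z'-z|)$, so $\calR$ would contain
arbitrarily large hyperbolic balls. These would map locally isometrically
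into the interior of $W_h$. This is impossible, because $W_h$ is compact
and has nonempty boundary.

\ital{Tops.} A {\em top} is a point $P=(z_P,d_P)\in\calR$, with
$|z_P|\le2b$ and $d_P\le H/2$, at which the downward vertical geodesic
crosses $\bdry\wt W$ perpendicularly into an end.

The hyperbolic distance between distinct tops is bounded below. To see
this, note that nearby points of $\calR$ are joined in $\calR$ by a short
path, since $r$ is 1-Lipschitz. Two nearby tops would therefore lie on
the same boundary component. But its developed image, a horosphere or an
equidistant surface, has only one top.

We claim that for each $z$ with $|z|\le3b/2$ and $r(z)>0$ there is a top
$P$ with
\begin{equation}\label{eq:top}
|z-z_P|+r(z)\le C\eta\,d_P .
\end{equation}
Choose $z'$ realizing the maximum that defines $r(z)$. Then
$|z-z'|+r(z)=t(z')$ and $r(z')=t(z')$. At height $t(z')$, the geodesic
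over $z'$ is at depth $h$ in some end. Its inner products with the
Killing fields $X$ and $iX$ are constant, and at depth $h$ they are
$O(\eta)$. So at depth $s$ it makes an angle $O(\eta e^s)$ with the
normal line.

Follow this geodesic upward. At height $1$ it is a bounded distance from
$x_n$, so its depth is bounded. It therefore leaves the end at a bounded
height $d$, and we may suppose $H$ was chosen so that $d\le H/4$. We have
$t(z')\le\eta d$. At $(z',d)$ the normal makes an angle $O(\eta)$ with
the vertical, so the developed boundary has its top within hyperbolic
distance $O(\eta)$ of this point. Since $r(z')\le\eta d$, that top lies
in $\calR$. This proves (\ref{eq:top}).

\ital{Selecting disks.} For a top $P$, let $\kappa_P$ be the coefficient
of $z^2$ in the field $X$ of its end. Then $|\kappa_P|\asymp1/d_P$. Let
$\Delta_P$ be the closure of
$$\Bigl\{z:\operatorname{Im}\frac{-1}{\kappa_P(z-z_P)}>K\Bigr\}.$$
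This is a disk of radius $q_P\asymp d_P/K$ with $z_P$ on its boundary.
Only finitely many of the radii exceed any given positive number. Take
the disks in order of decreasing radius, and {\em select} each one that
is disjoint from those already selected. Call a selected disk $\Delta_P$
{\em good} if $r\le K^{-2}d_P$ on it.

We claim that the good disks cover $\{|z|\le b\}$ except for a set of
area at most $CK^4\eta^2$. Let $z$ lie in no good disk, with $r(z)>0$.
\begin{itemize}
\item If $z$ lies in no selected disk, let $P$ be the top given by
(\ref{eq:top}).
\item If $z$ lies in a selected disk $\Delta_{P'}$, choose
$z_1\in\Delta_{P'}$ with $r(z_1)>K^{-2}d_{P'}$. Let $P$ be the top given
by (\ref{eq:top}) for $z_1$. Then $q_{P'}\le CK\eta\,d_P$.
\end{itemize}
In both cases $|z-z_P|\le CK\eta\,d_P$, which is less than $q_P$ for
large $n$. Moreover $z$ lies in no selected disk of radius at least
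$q_P$. But $\Delta_P$ meets some selected disk $\Delta$ of radius
$q\ge q_P$, possibly itself. Hence $z_P$ is within $2q_P$ of the circle
$\bdry\Delta$.

Fix $\Delta$. Since tops are separated, at most $C(1+q/d)$ of these tops
$P$ have height between $d$ and $2d$. All have height at most $CKq$.
Summing over dyadic $d$ gives $\sum d_P^2\le CK^2q^2$. The points $z$
associated with $\Delta$ therefore occupy area at most $CK^4\eta^2q^2$.
The selected disks are disjoint and lie in a bounded set, so the claim
follows.

For large $n$ we can thus choose finitely many good disks, each meeting
$\{|z|\le b\}$, that cover it except for area $K^{-2}$. Choose
$r_0\in(0,1/n)$ less than $K^{-2}d_P$ for each of them.

\ital{A quasiregular map.} Define
$$\varphi(z)=F\bigl(z,r(z)+r_0\bigr)(z).$$
At height $H$ we have $F=1+O(\delta)$, so Lemma~\ref{lem:ray} applies
along every vertical line with $\theta=O(\delta)$. In particular
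$\varphi$ is finite. For fixed $t<1$ and large $n$, the lemma also gives
$\varphi(z)=F(z,t)(z)+O(\delta\sqrt t\,)$. It follows that
\begin{equation}\label{eq:converge}
(\varphi(z)-z)/\delta_n\to V(z)\qquad\text{uniformly on }\{|z|\le3b\}.
\end{equation}
Since $r$ is 1-Lipschitz, $\varphi$ is Lipschitz, and (\ref{eq:norm})
shows that $d\varphi$ is a complex multiple of $dz+O(\delta)|dz|$. Thus
$|\dbar\varphi|\le C\delta|\partial\varphi|$ almost everywhere. As
$\varphi$ is uniformly bounded, Caccioppoli's inequality gives
\begin{equation}\label{eq:energy}
\int_{|z|\le2b}|\partial\varphi|^2\le C .
\end{equation}

\ital{The estimate on a good disk.} We claim that for large $n$ each of
the chosen disks satisfies
\begin{equation}\label{eq:good}
\Bigl|\int_{\Delta_P}\dbar\varphi\Bigr|\le
\frac{C\delta}{K}\int_{\Delta_P}|\partial\varphi| .
\end{equation}
It suffices to prove this along a subsequence of an arbitrary sequence of
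such disks. Apply a similarity so that $P=o$, and let $V_*$ be a blow-up
at the points $\Phi(P)$. Put $g=F(P)$ and $a=g'(0)$. Lemma~\ref{lem:ray},
applied above $P$, gives $g'=a(1+O(\delta))$ on bounded sets.

Since the disk is good, $\Delta_P\times[2K^{-2},1]$ lies in $\calR$, and
$r+r_0\le2K^{-2}$ on $\Delta_P$. By (\ref{eq:zygmund}), for
$z\in\bdry\Delta_P$,
$$g^{-1}F(z,2K^{-2})(z)=z+\delta\bigl(V_*(z)+O(K^{-2})+o(1)\bigr).$$
By Lemma~\ref{lem:ray}, descending from height $2K^{-2}$ to height
$r+r_0$ changes the left side by $O(\delta K^{-2})$. Hence on
$\bdry\Delta_P$
$$\varphi=g+a\delta\bigl(V_*+O(K^{-2})+o(1)\bigr).$$
Stokes' theorem and Lemma~\ref{lem:cancel} now give
$|\int_{\Delta_P}\dbar\varphi|\le C|a|\delta K^{-3}$. Stokes' theorem
also gives
$|\int_{\Delta_P}\partial\varphi|=(1+o(1))|a|\area\Delta_P\asymp|a|K^{-2}$.
This proves (\ref{eq:good}).

\ital{Conclusion.} On each chosen disk $\chi$ is constant up to $O(1/K)$.
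By (\ref{eq:good}) and (\ref{eq:energy}), these disks together contribute
$O(\delta/K)$ to $\int\chi\,\dbar\varphi$. The rest of the support of
$\chi$ has area at most $K^{-2}$. It too contributes $O(\delta/K)$, by
(\ref{eq:energy}) and the Cauchy--Schwarz inequality. Integrating by
parts and using (\ref{eq:converge}), we get $|\int V\dbar\chi|\le C/K$.
\qed

\head{Proof:} {\em (of Theorem~\ref{thm:inflexible}).} If the theorem
fails, there is a sequence satisfying (\ref{eq:sequence}) with
$\delta_n=\|\rho_n\|>0$. We construct smaller gauges by averaging.

Fix a large number $D$. For $x$ of depth at most $1$ and
$\xi\in\chat$, let $x_\xi$ be the point at distance $D$ from $x$ in the
direction of $\xi$. Consider the vector field
$$\xi\mapsto\log\bigl(F(x)^{-1}F(x_\xi)\bigr)(\xi).$$
Let $U(x)\in\lie$ be its orthogonal projection, for the $L^2$ inner
product of the visual metric from $\dev x$. Put $F'(x)=F(x)\exp U(x)$.
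The construction is natural, so $F'$ has the same equivariance as $F$.

In a blow-up, $\delta_n^{-1}\log(F(o)^{-1}F'(x))$ converges to the
projection of the field $\xi\mapsto Z(x_\xi)(\xi)$. This field is
$V+O(e^{-D})$. By Proposition~\ref{prop:trivial} its projection is also
$V+O(e^{-D})$ at $x$, and $V$ does not depend on $x$. The basepoints
$x_n$ were arbitrary. So for large $n$, all $x\in\wt W$, and all $y$
within distance $1$ of $x$,
$$F'(x)^{-1}F'(y)=1+O(e^{-D}\delta_n)\quad\text{at }x.$$

Finally, fix a smooth bump function $\beta\ge0$ supported in $[0,1)$ and
equal to $1$ near $0$. Let $F''(x)$ be the unique $g$ near $F'(x)$ with
$$\int\beta(d(x,y))\log\bigl(g^{-1}F'(y)\bigr)\,dy=0 .$$
This map is again equivariant. By the implicit function theorem it is a
$Ce^{-D}\delta_n$-gauge for $\rho_n$, where $C$ does not depend on $D$.
For large $D$ this contradicts $\delta_n=\|\rho_n\|$. \qed

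\section{The deformation polydisk}

We now turn the estimate into an existence theorem. Decrease $\delta_0$
so that the results of Section~3 apply. Put $\eps_1=\delta_0/4C_0$. Let
$W$ be a piece with $k$ boundary tori and with $|u_T|^2<\eps_1/2$ for
all $T$. Let
$$B=\{\tau\in\cx^k:|\tau_T|<\eps_1\text{ for all }T\},$$
and let $\calV$ be the set of conjugacy classes of representations with
$\|\rho\|<\delta_0$ and $\tau(\rho)\in B$. It contains $\rho_0$.

\begin{theorem}\label{thm:polydisk}
The map $\tau\colon\calV\to B$ is surjective. If all ends of $W$ are
cusps, it is biholomorphic.
\end{theorem}

\head{Proof:} By Corollary~\ref{cor:irreducible}, $\calV$ is an open set
of irreducible characters in the character variety of $W$, which is
affine. Over $B$ we have $\eps(\rho)<2\eps_1$. So by
Theorem~\ref{thm:inflexible}, $\calV$ is also the part of the compact set
$\{\|\rho\|\le\delta_0/2\}$ lying over $B$. Thus $\tau\colon\calV\to B$
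is proper. Its fibers are compact analytic subsets of an affine variety,
and so are finite.

Each $\rho\in\calV$ is the holonomy of a hyperbolic structure, so it
lifts to $\SL_2(\cx)$. Thurston showed that a component of the character
variety has dimension at least $k$ if it contains an irreducible
representation that is nontrivial on each of $k$ boundary tori
(\cite{Th}, \cite[Prop. 3.2.1]{CS}). By Remmert's proper mapping theorem,
every irreducible component of $\calV$ therefore maps onto $B$.

Suppose the ends are cusps. If $\tau(\rho)=0$ then $\eps(\rho)=0$, so
$\|\rho\|=0$ and $\rho$ is conjugate to $\rho_0$. At the complete
structure the character variety is smooth, and the $\tau_T$ are local
coordinates \cite{Th,NZ}. So $\tau$ has degree one, and is biholomorphic.
\qed

For the rest of this section, let $W$ be the complement of the standard
cusps in a finite volume manifold $N$. By Lemmas~\ref{lem:standard} and
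\ref{lem:unique}, each $\rho\in\calV$ determines a tubular structure and
maps $J_T(\rho)$. These maps are continuous in $\rho$, since gauges can
locally be chosen continuously. The relation
$\rho(\lambda)=\exp((J_T\lambda)X')$ then shows that $J_T(\rho)c$ is
holomorphic in $\rho$ for each $c\in\cx$. Note that the relative length
of a class $c\in\cx$ is simply $|c|$.

\begin{cor}\label{cor:surgery}
There is $L_0$ with the following property. Let
$c_T\in\cx\cup\{\infty\}$ satisfy $|c_T|\ge L\ge L_0$ for all $T$. Then
exactly one $\rho\in\calV$ gives a tubular structure $N(c)$ with Dehn
surgery coefficients $c_T$. It satisfies $\|\rho\|\le CL^{-2}$. It
depends continuously on $c$, and real-analytically on the finite $c_T$.
\end{cor}

\head{Proof:} For $v$ in a polydisk $\{|v_T|<v_1\}$ of small fixed
radius, let $\rho_v\in\calV$ satisfy $\tau_T=4\sinh^2(v_T/2)$. With a
suitable choice of the signs of the $v_T$, its coefficients are $c_T$
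exactly when
$$v_T=2\pi i\big/J_T(\rho_v)c_T\qquad\text{for all }T,$$
where the right side is $0$ if $c_T=\infty$. For every $\rho\in\calV$ we
have $|2\pi/J_T(\rho)c_T|\le4\pi/L$. So if $L_0\ge8\pi/v_1$, every
solution lies in the polydisk, and the right side is a holomorphic
self-map of the polydisk with relatively compact image. Such a map
strictly contracts the Kobayashi metric. It has a unique fixed point,
which depends on parameters as stated. There $\eps(\rho)\le CL^{-2}$, and
we apply Theorem~\ref{thm:inflexible}. \qed

\begin{cor}\label{cor:rigid}
Let $W'$ be a piece with $|u_T|^2\le\eps$ for all $T$, where $\eps$ is
small. Then $W'$ is $(1+C\eps)$-bi-Lipschitz to the complement of
horoball cusps in a complete finite volume manifold $N$. The tubular
structure of $W'$ is $N(c)$, where $c$ is its vector of Dehn surgery
coefficients, and $|c_T|\ge1/(C\sqrt\eps)$.
\end{cor}

\head{Proof:} Theorem~\ref{thm:polydisk} gives a representation with
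$\tau=0$. By Theorem~\ref{thm:inflexible} it has a $C\eps$-gauge, which
we may take to be standard. All ends of the resulting structure $N$ are
cusps. This proves the first assertion.

For the second, first move $\bdry W'$ a bounded distance into the ends so
that its systoles are less than $\sigma_0/2$. This changes $\mu$ by a
bounded factor, and by Mostow--Prasad rigidity it does not change $N$.
The image of $W'$ in $N$ now contains the standard piece $W$. The
pointwise inverse of the gauge just constructed is a $C\eps$-gauge on $W$
for the holonomy $\rho$ of $W'$. The short curves of $W$ have bounded
length on $\bdry W'$, so $|\tau_T(\rho)|\le C\eps$. Hence $\rho\in\calV$.

Making this gauge standard moves its developing map by $O(\eps)$. The last
paragraph of the proof of Lemma~\ref{lem:unique} then shows that the
structure it defines is the tubular structure of $W'$. Finally
$|c_T|\asymp1/|u_T|$, so Corollary~\ref{cor:surgery} identifies this
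structure with $N(c)$. \qed

\section{Proofs of the main theorems}

\head{Proof:} {\em (of Theorems~\ref{thm:drill} and \ref{thm:fill}).}
Suppose first that the manifold has finite volume.
Theorem~\ref{thm:drill} follows from (\ref{eq:short}) and
Corollary~\ref{cor:rigid}, applied to the complement of the standard
cusps and the standard tubes about $\calC$. Theorem~\ref{thm:fill} is
Corollary~\ref{cor:surgery}, with $c_T=\infty$ at the cusps that are not
filled. In both cases the bi-Lipschitz map extends over the cusps that
persist. The core lengths are given by (\ref{eq:core}), since
$\|J_T-\mathrm{id}\|\le CL^{-2}$.

For the general case we use the fact that every tame hyperbolic
3-manifold is a geometric limit of finite volume manifolds \cite{FPS2}.
This is a consequence of the density theorem \cite{BB,NS,Oh} and of
Brooks' circle packing construction \cite{Brooks}. An arbitrary
hyperbolic 3-manifold is a geometric limit of its covers with finitely
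generated fundamental group, and these are tame \cite{Ag,CG}. So it too
is a geometric limit of finite volume manifolds.

Let $W$ be the complement of the standard tubes to be drilled, or of the
standard cusps to be filled. Exhaust $W$ by compact connected sets $W^j$,
each containing every boundary torus that it meets. Choose a finite
volume manifold $M_j$ containing a nearly isometric copy of a large
neighborhood of $W^j$, with error tending to zero. In the drilling case,
the boundary tori in $W^j$ correspond to standard tubes in $M_j$ about
geodesics of nearly the same lengths. In the filling case they correspond
to cusps, or to tubes whose cores are as short as we please. By the finite
volume case we may drill those cores with negligible error, and so assume
that they are all cusps.

Apply the finite volume theorem to these tubes or cusps of $M_j$. We
obtain developing maps on larger and larger compact subsets of $\wt W$.
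They are locally $(1+\delta+o(1))$-bi-Lipschitz, where $\delta=C\ell$ or
$CL^{-2}$. Normalize them at a basepoint and apply Ascoli's theorem. The
limit is the developing map of a hyperbolic metric on $W$ that is
$(1+\delta)$-bi-Lipschitz to the original.

On each boundary torus the data $X'$, $\psi$ and $J$ converge along a
diagonal subsequence. So the limit has standard form there, and the
equation $u(X')=0$, or $u(X')Jc_T=\pm2\pi i$, persists. Attach the
corresponding tubular ends. Since $W$ is complete as a metric space and
its boundary components are uniformly separated, the result is complete
except at the cores of these ends. If each end is a cusp or has a slope
as its coefficient, the completion is a smooth complete hyperbolic
manifold. The core lengths again follow from (\ref{eq:core}). \qed

\head{Proof:} {\em (of Theorem~\ref{thm:cone}).} We may take
$\sigma_0<\sigma/4$, so that $\mu$ depends on $\sigma$. Shrink the given
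tubes until they are standard. Their complement is a piece with
$|u_T|^2\le C\eps$, by (\ref{eq:short}). By Corollary~\ref{cor:rigid} the
link complement has a complete structure $N$, and $M$ is the completion
of $N(c)$. Here $c_T=(2\pi/\alpha_T)m_T$, where $m_T$ is the meridian, and
$|c_T|\ge1/(C\sqrt\eps)$.

Decreasing $\alpha_T$ increases $|c_T|$, so (1) follows from
Corollary~\ref{cor:surgery}. By Mostow--Prasad rigidity the topology
determines $N$, and the meridians and cone-angles determine $c$. This
gives (2). \qed

\head{Proof:} {\em (of Corollary~\ref{cor:systole}).} Drill all geodesics
of length at most $\ell$, where $\ell$ is small compared to $\sigma_0$.
Let $W$ be the complement of their standard tubes in $M$. A closed
geodesic of length less than $\ell/2$ in the new manifold avoids the new
cusps. It gives an essential loop in $W$ of length less than $\ell$.

Such a short loop lies far from $\bdry W$. It is essential in $M$ as
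well, since otherwise it would bound a small disk in $W$. So it lies in a
cusp of $M$, or in a Margulis tube whose core has length less than $\ell$.
In the first case it remains parabolic in the new metric. In the second
case that tube was drilled, and the loop cannot lie in $W$. Both are
contradictions. \qed

\head{Proof:} {\em (of Corollary~\ref{cor:volume}).} The cone-manifolds
$N(2\pi c/\alpha)$, for $0\le\alpha\le2\pi$, join $N$ to $N(c)$. By
(\ref{eq:core}) their singular components have lengths
$$\ell_T(\alpha)=\alpha\hat L(c_T)^{-2}\bigl(1+O(L^{-2})\bigr).$$
Integrate the Schl\"afli formula $d\vol=-\frac12\sum_T\ell_T\,d\alpha$
(see \cite{CHK}). \qed

\end{document}
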